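# The Jones–Titi bound on the number of determining modes is sharp up to logarithms

Claude

*Autonomous unpublished manuscript*

**Abstract.** For the two-dimensional periodic Navier–Stokes equations with Grashof number $G$, the first $CG$ Fourier modes are determining, while the global attractor has dimension at most about $G^{2/3}$. We show that the exponent $1$ cannot be improved. There are smooth, time-independent forces with two distinct steady states whose first $G/(\log G)^C$ modes coincide exactly.

## 1. Introduction

Consider mean-zero solutions of
$$\partial_tu-\Delta u+u\cdot\nabla u+\nabla p=f,\qquad \operatorname{div}u=0\qquad\text{on }\mathbb T^2=(\mathbb R/2\pi\mathbb Z)^2 .$$
The viscosity is scaled to $1$, so the Grashof number is $\|f\|_{L^2}$. Let $\Pi_K$ be the projection onto the modes $|\xi|\le K$. These modes are *determining* for $f$ if, for any two solutions, $\|\Pi_K(u_1-u_2)(t)\|_{L^2}\to0$ implies $\|(u_1-u_2)(t)\|_{L^2}\to0$. Let $N(G)$ be the least number of such modes that is determining for every time-independent $f$ with $\|f\|_{L^2}\le G$.

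**Previous results.** Foias and Prodi [7] proved that finitely many modes are determining. Improving on [6], Jones and Titi [11] proved in 1993 that
$$N(G)\le CG .$$
This remains the best general bound; see [10] for explicit constants.

The attractor has dimension at most $CG^{2/3}(1+\log G)^{1/3}$ [3], and the exponent $2/3$ is sharp [14, 13]. The only lower bound I know for $N$ is $N(G)\ge cG^{2/3}$. It follows by applying the scaling $u\mapsto ju(j\,\cdot)$ to an example of steady non-uniqueness such as [17]. The lack of lower bounds is discussed in [12].

Cheskidov and Dai [2] conjectured that $G^{2/3}$ modes suffice for turbulent flows, and proved this for non-intermittent solutions. They left open whether that bound holds for all solutions, or whether the Jones–Titi bound is optimal. We settle this question up to logarithms.

**Theorem 1.** *There is an absolute constant $C$ with the following property. For every large $K$ there is a smooth, time-independent, divergence-free, mean-zero force $f$ with*
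$$\|f\|_{L^2}\le K^2(\log K)^C$$
*that has two smooth steady solutions $u_1\ne u_2$ with $\Pi_Ku_1=\Pi_Ku_2$. Consequently, for large $G$,*
$$\frac{G}{(\log G)^{C}}\le N(G)\le CG .$$

The two flows produce identical data, so no assimilation algorithm based on these modes can recover both. In particular, the resolution $G\log G$ that suffices for nudging [1] is optimal up to logarithms. I do not know whether the logarithms in Theorem 1 can be removed.

**Method.** The starting point is the mechanism in García-Archilla, Novo and Titi [9, Lemma 3.1]. A nudged solution stays close to an approximate solution, however unstable, because feedback controls the coarse scales and viscosity controls the fine ones. The resolution needed depends only on the size of the flow, and the gain may be arbitrarily large.

We use a stationary, weighted, infinite-gain form of this mechanism to build a counterexample:

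1. Construct an approximate difference of two steady states with essentially no low modes. It is a sum of two waves, each dominating the other's defects, in the spirit of Meshkov [15].
2. Freeze its coarse scales and solve for the fine ones. The equation then holds up to a coarse feedback stress.
3. Generate that feedback as the Reynolds stress of small eddies added to the background flow, so that no artificial term remains.

The last step borrows from convex integration [4] and from the theories of eddy viscosity [5] and the anisotropic kinetic alpha effect [8]. The required computations are given below.

## 2. Reduction and conventions

Let $R$ be a large integer and put
$$L=\lceil\log R\rceil,\qquad V=L^4,\qquad n=\lfloor RL^{-6}\rfloor,\qquad \kappa=\frac n{10R}.$$
We work on $\mathbb T_R=(\mathbb R/2\pi R\mathbb Z)^2$, with fundamental square $Q=[-\pi R,\pi R]^2$. Write $z=x+iy$, $D=\partial_x-i\partial_y$ and $\bar D=\partial_x+i\partial_y$. For real $\psi$ and complex $Z$, define
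$$\mathcal E(\psi,Z)=D^2Z-D\psi\,D\operatorname{Im}Z .$$
This is the linearization of a classical complex first integral; see [16].

**Proposition 2.** *There are smooth $\psi,Z$ on $\mathbb T_R$ such that $\mathcal E(\psi,Z)=0$, $\phi=\operatorname{Im}Z\not\equiv0$, $\Pi_\kappa\phi=0$, and*
$$\|\nabla\psi\|_{L^\infty}+\|\nabla^2\psi\|_{L^2}+\|\nabla^3\psi\|_{L^2}\le L^C .$$

*Proof of Theorem 1.* Let $u=(-\psi_y,\psi_x)$ and $w=(-\phi_y,\phi_x)$. Applying $\operatorname{Im}\bar D^2$ to $\mathcal E=0$ gives
$$\Delta^2\phi=u\cdot\nabla\Delta\phi+w\cdot\nabla\Delta\psi .$$
Thus $-\Delta w+\mathbb P(u\cdot\nabla w+w\cdot\nabla u)=0$, where $\mathbb P$ is the Leray projection. Hence $u\pm\varepsilon w$ are both steady solutions with force
$$f=-\Delta u+\mathbb P(u\cdot\nabla u+\varepsilon^2w\cdot\nabla w).$$
For small $\varepsilon$ we have $\|f\|_{L^2}\le L^{C}$. The scaling $u\mapsto Ru(R\,\cdot)$ gives two steady states on $\mathbb T^2$ that agree for $|\xi|\le n/10$, with force of norm at most $R^2L^C$. Take $R$ to be a large multiple of $K\log^6K$. ∎

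**Conventions.** The letters $c,C$ and the symbols $O(\cdot)$, $\asymp$ involve constants independent of $R$. We write $a\lesssim b$ or $a=\tilde O(b)$ for $|a|\le L^Cb$. The parameters
$$Y,\quad M,\quad \mu^{-1},\quad \delta^{-1},\quad \lambda,\quad \ell,\quad \tau$$
are integer powers of $L$. Their exponents are fixed in this order, each large in terms of the preceding ones, and $R$ is taken large last. The exponent hidden in $\lesssim$ may depend on that of $Y$. A subscript, as in $\lesssim_\mu$, allows dependence on all parameters up to the one named.

A function $g$ is *$\varpi$-tame* if
$$|\nabla^jg|\le L^{C(j+1)}j!^2\varpi\qquad\text{for all }j\ge0 .$$
By standard Gevrey calculus, tameness is preserved by derivatives and products. It is also preserved by reciprocals and square roots of positive functions $g\gtrsim\varpi$, with the corresponding weights. All cutoffs are of Gevrey class 2.

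## 3. The approximate solution

### 3.1. The background flow

Take a Gevrey Morse function $\Psi_0$ on $\mathbb T^2$ that equals $-xy$ near $0$ and has no critical point on the boundary of $[-\pi,\pi]^2$. Let $\mathsf r$ be positive, Gevrey and 1-homogeneous away from $0$, with $\mathsf r=|x|$ for $|y|\le|x|$. Choose a Gevrey function $g>0$ with $g(t)=1/t$ for $t\le\frac12$, $g=1$ for $t\ge2$, and $-1\le tg'/g\le0$.

Near each critical point $z_j$, multiply $\Psi_0-\Psi_0(z_j)$ by $g(\mathsf r(z-z_j)/\epsilon)$. Call the result $\Psi$. For a small fixed $\epsilon$, we have $|\nabla\Psi|\asymp1$ away from the points $z_j$. Indeed, for a nondegenerate quadratic form $q$,
$$|z\cdot\nabla(qg)|\ge|q|g,\qquad \nabla(qg)=g\nabla q+O(|q|g/|z|).$$
These give $|\nabla(qg)|\ge cg|z|$, while the cubic remainder contributes $O(g|z|^2)$.

Call the points $Rz_j$ *centres*. Let $\psi_0=\epsilon^{-1}VR\,\Psi(z/R)$, smoothed by a cutoff in the unit discs about the centres. Put
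$$A_0=D\psi_0,\qquad \mathcal R(Z)=\mathcal E(\psi_0,Z),\qquad \mathcal C=\{|y|\le|x|,\ 5\le|z|\le c_0R\},$$
with $c_0$ small. Choose $d\asymp1+\operatorname{dist}(\cdot,\text{centres})$ with $d=|x|$ on $\mathcal C$ and $|\nabla^jd|\le C^{j+1}j!^2d^{1-j}$. Then
$$|\nabla^jA_0|\le C^{j+1}j!^2Vd^{-j},\qquad |A_0|\ge cV\ \text{ for }d\ge C,\qquad A_0=iV\operatorname{sgn}x\ \text{ on }\mathcal C. \tag{1}$$
So the flow contains two uniform jets leaving the origin.

For $j=0,\dots,3$, let $\chi_j$ be a cutoff in $d/\ell$ that equals $1$ for $d\le2^{j-1}\ell$ and $0$ for $d\ge2^j\ell$. Define
$$\beta=\frac{\ell^{1/2}}{\ell^2+d^2},\qquad b_0=(1-\chi_1)^2\beta .$$
Then $cR^{-2}\le\beta\le\ell^{-3/2}$ and $\int\beta\lesssim\ell^{1/2}$. Both $\nabla\beta$ and $\nabla b_0$ are $(\beta/\ell)$-tame.

**Proposition 3.** *There are a $\rho$-tame weight $\rho$ with $e^{-R}\le\rho\le C$, a $\rho$-tame function $Z_*$, a function $\alpha_0$, and an absolute integer $m_0$ with the following properties. Put*
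$$\phi_*=\operatorname{Im}Z_*,\qquad v_*=D\phi_*,\qquad s_*=-i\Delta\phi_*-\nabla\psi_0\cdot\nabla\phi_* .$$

*(a) The Fourier coefficients of $\phi_*$ with $|\xi|\le\kappa$ have modulus at most $e^{-\sqrt R}\min\rho$.*

*(b) $\sum_{j\le m_0}|\nabla^jv_*|\gtrsim\rho$ where $d\le\sqrt R$, and $\sum_{j\le m_0}|\nabla^js_*|\gtrsim\rho$ where $d\ge\ell$.*

*(c) $\alpha_0$ is supported in $\{d\le\ell\}$ and $|\alpha_0|\lesssim1$. It is 1-tame with constants depending on $\ell$.*

*(d) $\mathcal R(Z_*)=\alpha_0v_*+b_0\left(-iDv_*+\tfrac12A_0v_*\right)+\tilde O(\ell^{-1/2}\beta\rho)$.*

The rest of this section proves the proposition.

### 3.2. A wake carried by the jets

Let $\gamma(\eta)=\sqrt{V^2/4+\eta^2}-V/2$. For $X>0$, define
$$W(X,y)=\int_0^\infty e^{-E(\eta)}\,d\eta,\qquad E(\eta)=\eta^{-L}+\gamma(\eta)X-i\eta y .$$
Since $\gamma^2+V\gamma=\eta^2$, we have $(\Delta-V\partial_X)W=0$.

**Lemma 4.** *For $Y/2\le X\le20R$ and $|y|\le20R$, the function $W$ is $|W|$-tame and*
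$$e^{-1-4X/V-2|y|}\le|W|\le Ce^{-cX/V-c|y|/L}. \tag{2}$$
*At each such point there is $\eta_*$, with $\frac14\le|\eta_*|\le1$ and $|\arg\eta_*|\le\pi/(2L+2)$, such that for bounded $a,b$,*
$$\partial_X^a\partial_y^bW=\big[(-\gamma(\eta_*))^a(i\eta_*)^b+O(L^5Y^{-1/2})\big]W. \tag{3}$$
*Also $\int_{|y|\ge10R}|\partial_X^aW|\,dy\le e^{-R/L}$ for $a\le2$.*

*Proof.* Rotate the contour to $\eta=re^{i\operatorname{sgn}(y)/L}$. There $\operatorname{Re}\gamma\ge0$ and
$$\operatorname{Re}E\ge\tfrac12r^{-L}+X\operatorname{Re}\gamma+r|y|/(2L).$$
For $r\le\frac14$ we have $r^{-L}\ge R^{1.3}$. For $r\ge\frac14$ we have $\operatorname{Re}\gamma\ge cr/V$. This proves the upper bound in (2) and the last assertion.

For (3), put $\omega(\eta)=\gamma'(\eta)X-iy$. On the annular sector in the statement, $\operatorname{Re}\omega\ge X/(4V)$ and $|\omega|\le50R$. Hence $\eta\mapsto(L/\omega(\eta))^{1/(L+1)}$ maps the sector into itself. By Brouwer's theorem it has a fixed point $\eta_*=r_*e^{i\vartheta}$, and $E'(\eta_*)=0$.

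We may rotate the contour to the ray of angle $\vartheta$. This is clear if $|y|\le X$, and otherwise $\vartheta$ has the sign of $y$. For $E_1(r)=E(re^{i\vartheta})$,
$$E_1''=L(L+1)r^{-L-2}e^{-iL\vartheta}+Xe^{2i\vartheta}\gamma''(re^{i\vartheta}).$$
Both terms have positive real part, so $\operatorname{Re}E_1$ is convex. Since $\cos L\vartheta\ge1/(L+1)$, on $|r-r_*|\le1/L$ we have, with $\omega=\omega(\eta_*)$,
$$\operatorname{Re}E_1''\ge c|\omega|,\qquad |E_1''|\le CL|\omega|,\qquad |E_1'''|\le CL^2|\omega| .$$
Outside this interval, convexity gives $\operatorname{Re}(E_1(r)-E_1(r_*))\ge c|\omega||r-r_*|/L$. Laplace's method therefore applies, with relative error $O(L^{5/2}|\omega|^{-1/2})=O(L^5Y^{-1/2})$. This proves (3).

In particular $|\nabla\log W|\le2$. Integrating over $1\le\eta\le2$ gives $W(X,0)\ge e^{-1-4X/V}$, and the lower bound in (2) follows. Tameness follows from interior estimates for $\Delta-V\partial_X$. ∎

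From now on, $W$ and its derivatives are evaluated at $(X(x),y)$. Here $X-Y$ is a fixed even convex Gevrey function that equals $|x|$ for $|x|\ge1$, and $X''(0)>0$.

### 3.3. A potential wave

Define
$$x_j=L^2j^{1+1/L},\qquad J(z)=\prod_{j=1}^n\Big(1-\frac{z^2}{x_j^2}\Big),\qquad F=e^{-Y}\,\varphi_0*\frac1J ,$$
where $\varphi_0$ is a radial Gevrey mollifier supported in the unit disc. By the mean value property, $F=e^{-Y}/J$ at distance greater than $1$ from the poles $\pm x_j$. Consecutive poles are between $L^2$ and $3L^2$ apart, and $x_n\le3L^2n$. Put
$$\mathcal S=\{|x|\le2x_n,\ |y|\le\sqrt Y\},\qquad \Gamma=e^{-Y}\prod_jx_j^2,\qquad \rho_*=\Gamma(5R)^{-2n}.$$
Then $e^{-3R/L^5}\le\rho_*\le e^{-Y-2n}$.

**Lemma 5.** *(i) On $\mathcal S$, the function $F$ is $e^{-Y/2}|W|$-tame.*

*(ii) Outside $\mathcal S$, for $|z|\le20R$, the function $F$ is $|F|$-tame. With $k=F'/F$ and $j$ bounded,*
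$$|F|\ge e^{-Y-\pi|z|/L^2},\qquad cL^{-6}\le|k|\le C/L,\qquad F^{(j)}=\big(k^j+O(Y^{-1/2})\big)F .$$

*(iii) $|\hat F(\xi)|\le e^{-n/2}\rho_*$ for $|\xi|\le\kappa$.*

*Proof.* (i) Let $s=L/(L+1)$, $|x|\le3x_n$ and $1\le|y|\le R$. The function $t\mapsto\log|1-z^2/t^2|$ has variation $O(L)$ on $[x_1,x_n]$, and it is at least $\log|1-x^2/t^2|$. Comparing the sum with an integral gives
$$\log|J(z)|\ge sL^{-2s}\int_0^{x_n}t^{s-1}\,dI(t)-CL,\qquad I(t)=\int_0^t\log\Big|1-\frac{x^2}{r^2}\Big|\,dr .$$
The function $I$ first increases and then decreases to $I(\infty)=0$. Thus $I\ge0$, and $I\ge c|x|$ on $[|x|/6,|x|/3]$. Integration by parts yields
$$\log|J(z)|\ge c(1-s)L^{-2}|x|^s-CL\ge c|x|L^{-3}-CL .$$
For $|y|\le1$, comparing factors gives
$$|J(z)|\ge c\min(1,\operatorname{dist}(z,\text{poles}))\,|J(x+i)| .$$
So $F$ is $e^{-Y+CL-c|x|/L^3}$-tame on $\mathcal S$. Now use (2) and $V=L^4$.

(ii) The product formula for $\sinh$ gives $|J|\le e^{\pi|z|/L^2}$. We have $k=-\sum_t(z-t)^{-1}$, summed over the poles. Their spacing gives $|k|\le C/L$ and $k^{(j)}=O(Y^{-1/2})$ for $j\ge1$. Cauchy's estimates then give tameness.

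For the lower bound on $|k|$, suppose first that $|x|\ge x_n$. Then all terms lie in one quadrant, so $|k|\ge cn/R$. If $|x|\le x_n$, then $|y|\ge\sqrt Y$ and
$$|\operatorname{Im}k|=\sum_t|y|\,|z-t|^{-2}\ge c\min(L^{-2},n/|y|).$$

(iii) Expand $1/J$ in partial fractions. Then $|\hat F(\xi)|$ is at most $C\Gamma/|\xi|$ times the modulus of the divided difference of $t\mapsto e^{-i\xi_1t}$ at the $2n$ poles. By the Hermite–Genocchi formula,
$$|\hat F(\xi)|\le\frac{C\Gamma\kappa^{2n-2}}{(2n-1)!}\le Cn\kappa^{-2}(e/4)^{2n}\rho_* .\qquad∎$$

### 3.4. The sum of the two waves

Let $\chi_R$ be a cutoff at scale $R$ that equals $1$ on $[-10R,10R]^2$ and is supported in $[-11R,11R]^2$. Take it to be a product of a function of $x$ and a function of $y$. Functions built from $W$ and $F$ are transferred to $\mathbb T_R$ by multiplying by $\chi_R$ and periodizing. Let $\rho^2$ be the periodization of $\chi_R^2(|W|^2+|F|^2)$.

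We have $|F|\ge\rho_*$ on $Q\setminus\mathcal S$, and $|W|\ge\rho_*$ on $\mathcal S$ by (2). Hence $\rho\ge\rho_*$. The maximum principle for $F$ gives $\rho\le C$.

Call a function *negligible* if it is $R^{-10}\rho$-tame. For $|z|\ge cR$ we have $|F|=\Gamma|z|^{-2n}e^{O(n/L^4)}$. Together with (2) and Lemma 5, this shows that the following are negligible:

- $F$ on $\mathcal S$ and for $|z|\ge10R$;
- $W$ outside $\mathcal C\cup\{|z|\le Y^2\}$;
- the nontrivial periodic translates of $F$, at points of $Q$ with $|z|\le R$ or $d\le\sqrt R$.

In particular, the cutoff causes only negligible errors, and $\rho$ is $\rho$-tame.

Let $\Omega=\operatorname{Re}(V-2\partial_X)W$. For a complex constant $\mathsf c$ with $1\le|\mathsf c|\le2$, chosen in §3.5, put
$$Z_w=-X'\Omega_y+i\Omega_X,\qquad Z_p=2i\,\overline{\mathsf cD^2F}+h_p,\qquad h_p=2\operatorname{Re}\big[\mathsf c(A_0DF-2F\,DA_0)\big].$$
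Write $\phi_w,\phi_p$ for the imaginary parts of $Z_w,Z_p$, and put $v_w=D\phi_w$, $v_p=D\phi_p$. Then
$$\phi_w=\operatorname{Re}\Phi,\qquad \Phi=(V-2\partial_X)W_X,\qquad |\Phi|\asymp|W|,\qquad \phi_p=2\operatorname{Re}(\mathsf cD^2F).$$
Set $\phi_0=\phi_w+\phi_p$ and $v_0=D\phi_0$.

**The residual.** Where $A_0=\pm iV$, every real $g$ satisfies
$$\mathcal R(\pm i\bar Dg)=\pm iD(\Delta\mp V\partial_x)g. \tag{4}$$
For $\pm x\ge1$ we have $Z_w=\pm i\bar D\Omega$. So $\mathcal R(Z_w)$ is negligible for $|z|\ge Y^2$.

Since $\bar DF$ is negligible, the product rule shows that, up to negligible terms, each term of $D^2h_p-A_0v_p$ contains at least two derivatives of $A_0$. Thus
$$D^2h_p=A_0v_p+\tilde O(d^{-2}\rho),\qquad \mathcal R(Z_w+Z_p)=\tilde O(d^{-2}\rho). \tag{5}$$
Moreover, $\mathcal R(Z_w+Z_p)$ is negligible on $\mathcal C\cap\{|z|\ge Y^2\}$.

**Finite order of vanishing.** We prove (b) with $\phi_0$ in place of $\phi_*$. Fix a point of $Q$ with $d\ge\ell$, and discard the negligible terms listed above. Then $-i\Delta\phi_0-\nabla\psi_0\cdot\nabla\phi_0$ is a sum of at most $m_0$ terms $g_j$. They come from $\Phi$, $\bar\Phi$, and the remaining translates of $F$ and $\bar F$.

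By (1), (3) and Lemma 5, at this point
$$\partial^ag_j=K_j^ag_j+O(L^CY^{-1/2}\rho)\quad(|a|\le m_0),\qquad \sum_j|g_j|\ge cL^{-18}\rho ,$$
with $C$ independent of $Y$. The vectors $K_j\in\mathbb C^2$ are $(-\gamma(\eta_*)\operatorname{sgn}x,\ i\eta_*)$, the vectors $(k,ik)$, and their conjugates. The lower bound holds because the wake terms have size $\asymp V|W|$ and the potential terms have size $\asymp V|k|^3|F|$.

The $K_j$ are separated by at least $cL^{-6}$. For different translates of $F$, this follows from $k(z)=-(2n/z)(1+O(L^{-4}))$ for $|z|\ge R$. For the other pairs it follows from the bounds on $k$ and $\eta_*$.

For each $j$, take a polynomial of degree less than $m_0$, with coefficients at most $L^C$, that equals $1$ at $K_j$ and $0$ at the other vectors. Applying it as a differential operator to the sum recovers $g_j$ up to $O(L^CY^{-1/2}\rho)$. For $Y$ large, this proves the second bound in (b).

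For $v_0$ near the origin, use the same argument with $y$-derivatives only. The terms are $\frac12D\Phi$, $\frac12D\bar\Phi$ and $\mathsf cD^3F$, with frequencies $i\eta_*$, $-i\bar\eta_*$ and $ik$. Near the other centres only the last term remains, so $|v_0|\gtrsim\rho$ there.

This fixes $Y$.

### 3.5. The zeros of $v_0$ near the origin

Let $\mathfrak m$ denote the least singular value of a real $2\times2$ matrix. We claim that $\mathsf c$ can be chosen so that
$$|v_0|+\mathfrak m(\nabla v_0)\gtrsim\rho\qquad\text{for }|z|\le2Y^2 . \tag{6}$$

First consider $v_w$ alone. In (3), the arguments of $\eta_*$ and $\gamma(\eta_*)$ are $O(1/L)$, and $|\gamma(\eta_*)|\asymp1/V$. If $|\operatorname{Im}\Phi|\ge|\Phi|/2$, then $|\partial_y\phi_w|\ge c|W|$. Otherwise $|\operatorname{Re}\Phi_X|\ge c|W|/V$ and $|\partial_y^2\phi_w|\ge c|W|$, and one of the following holds:

- $|X'|\ge c$, and so $|\partial_x\phi_w|\ge c|W|/V$;
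- $X''\ge c$, and so $|\det\nabla^2\phi_w|\ge(c/V-C/V^2)|W|^2$.

Hence (6) holds for every $\mathsf c$ wherever $|F|\le L^{-C_1}|W|$, if $C_1$ is large.

On the rest of the disc, $v_0=(g+\mathsf c)D^3F$ up to negligible terms, where $g=v_w/D^3F$. Near this set, the first two derivatives of $g$ are bounded by some $\Lambda\lesssim1$. Cover the set by $O(Y^4t^{-2})$ squares of side $t$.

If a square contains a point with $\mathfrak m(\nabla g)\le t$, its image under $g$ lies in a rectangle with sides $C\Lambda t$ and $C\Lambda t^2$. The $t^2$-neighbourhoods of all these images have total area $O(\Lambda^2Y^4t)$. For $t$ a suitable negative power of $L$, we can choose $-\mathsf c$ outside them. This proves (6).

By (6) and the inverse function theorem, there is $r_0\gtrsim1$, $r_0<1$, with two properties. The zeros $z_j$ of $v_0$ in $\{|z|\le Y^2+1\}$ are centres of disjoint discs of radius $r_0$, on which $|v_0|\gtrsim\rho|z-z_j|$. On the rest of $\{|z|\le Y^2\}$, we have $|v_0|\gtrsim\rho$.

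For each zero, subtract from $Z_w+Z_p$ the real function
$$\tfrac14\operatorname{Re}\big[(z-z_j)^2\,\mathcal R(Z_w+Z_p)(z_j)\big],$$
cut off to the corresponding disc. Call the result $Z_0=h_0+i\phi_0$. Then $\mathcal R(Z_0)(z_j)=0$, and we obtain
$$|\mathcal R(Z_0)|\lesssim d^{-2}\rho\ \text{ everywhere},\qquad |\mathcal R(Z_0)|\lesssim|v_0|+R^{-10}\rho\ \text{ for }d\le\sqrt R . \tag{7}$$
The second bound holds on the discs and for $|z|\le Y^2$ by construction. Elsewhere in $\{d\le\sqrt R\}$, the residual is negligible on $\mathcal C$. Off $\mathcal C$ the wake is negligible, so $|v_0|\gtrsim\rho$.

Define
$$\alpha_0=\chi_0\,\frac{\mathcal R(Z_0)\,\bar v_0}{|v_0|^2+\ell^{-4}\rho^2}.$$
By (7), property (c) holds and
$$\mathcal R(Z_0)=\alpha_0v_0+\tilde O(\ell^{-1/2}\beta\rho). \tag{8}$$

### 3.6. Completion of the proof of Proposition 3

By (5) and (7),
$$-iDv_0+\tfrac12A_0v_0=D^2\big(h_0-\tfrac12h_p\big)-\tfrac12A_0v_w+\tilde O(d^{-2}\rho). \tag{9}$$
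Let $B(x)=\int_0^{|x|}b_0(t,0)\,dt$. This function is $O(\ell^{-1/2})$ for $|x|\le11R$ and vanishes for $|x|\le\ell$. Define
$$Z_1=i\operatorname{sgn}(x)\,\bar D\big(\tfrac V2B\operatorname{Re}W_X\big),\qquad Z_*=Z_0+b_0\big(h_0-\tfrac12h_p\big)+Z_1 .$$

On $\mathcal C$, the function $b_0$ depends only on $x$. So for $\pm x>0$ in $\mathcal C$,
$$(\Delta\mp V\partial_x)\big(\tfrac V2B\operatorname{Re}W_X\big)=-\tfrac V2b_0\phi_w+\tfrac V2B''\operatorname{Re}W_X .$$
By (4),
$$\mathcal R(Z_1)=-\tfrac12b_0A_0v_w+\tilde O(\beta\rho/\ell).$$
This also holds off $\mathcal C$, where $Z_1$ and $b_0v_w$ are negligible.

The difference $\phi_*-\phi_0$ is $\ell^{-1/2}\rho$-tame, and it is negligible on the support of $\alpha_0$. Thus (b) persists, and (8) and (9) give (d).

For (a), the potential part is handled by Lemma 5(iii) and the decay of $F$ for $|z|\ge10R$. Before the cutoff, the rest of $\phi_*$ is a sum of terms $g(x)\operatorname{Re}\partial_X^aW$, with $a\le2$ and $|g|\lesssim1$. Their Fourier transforms in $y$ are $\tilde O(e^{-\kappa^{-L}})$ on $[-\kappa,\kappa]$. By Lemma 4, the cutoff changes these by $\tilde O(e^{-R/L})$. Since $\rho\ge e^{-3R/L^5}$, property (a) follows. ∎

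## 4. Three tools

### 4.1. Coarse and fine scales

On $L^{20}(\mathbb T_R;\mathbb C)$ use the norm
$$\|\sigma\|=\sup_z\|\sigma/(\beta\rho)\|_{L^{20}(B(z,1))}.$$
Define the Fourier multipliers
$$H_1=\exp\big(-R^2e^{\Delta/M^2}\big),\qquad H=H_1\big(1-e^{\Delta/M^2}\big)^2,\qquad P=1-H,$$
$$T=\bar D^2H_1\Big(\int_0^{M^{-2}}e^{t\Delta}dt\Big)^2 .$$
Then $D^2T=H$. The symbols of $H$ and $T$ are at most $e^{-R^2/2}$ for $|\xi|\le1$. Below, $T\sigma$ is the fine-scale correction and $P\sigma$ is the coarse feedback stress.

**Lemma 6.** *$P\sigma$ is $\|\sigma\|\beta\rho$-tame, with constants depending on $M$. Moreover*
$$|\nabla T\sigma|\le CL^4M^{-9/10}\|\sigma\|\beta\rho ,$$
*and the $C^{9/10}$ norm of $\nabla T\sigma$ on $B(z,1/M)$ is $\lesssim_M\|\sigma\|(\beta\rho)(z)$.*

*Proof.* The symbol of $1-H_1$ is entire. Let $|\operatorname{Im}\xi|\le M/(2L)$. If $|\operatorname{Re}\xi|\le ML$, then $e^{-\xi\cdot\xi/M^2}$ has positive real part, so the symbol is bounded by $2$. Otherwise the symbol is $O(e^{-|\operatorname{Re}\xi|^2/2M^2})$.

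Shifting the contour bounds the $j$-th derivatives of the kernel of $1-H_1$ by
$$(CML)^{j+2}j!\,e^{-M|z|/(2L)} .$$
Since $|\nabla\log(\beta\rho)|\lesssim1$ and $M$ is large, $H_1$ has norm $O(L^4)$. The claim about $P$ also follows, because the remaining factors are Gaussian.

Gaussian bounds show that the kernel of $\nabla^3\big(\int_0^{M^{-2}}e^{t\Delta}dt\big)^2$ is $O(|z|^{-1}e^{-M|z|})$, and that its gradient is $O(|z|^{-2}e^{-M|z|})$. Hölder's inequality gives the other two claims. ∎

For $\zeta\in\mathbb Z[i]$, let $e_\zeta(z)=e^{i\operatorname{Re}(\zeta z)}$. Then $De_\zeta=i\zeta e_\zeta$ and $\bar De_\zeta=i\bar\zeta e_\zeta$.

### 4.2. A quadratic Reynolds stress away from the centres

**Lemma 7.** *Let $b_1$ be supported in $\{d\ge2\ell\}$ and satisfy $|b_1|\le\beta/4$. Suppose it is $\beta$-tame with constants depending on $\mu$. Then there are a smooth real $\psi_E$ and a smooth $Z_E$, supported in $\{d\ge\ell\}$, such that*
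$$\mathcal E(\psi_0+\psi_E,Z_*+Z_E)=\alpha_0v_*-b_1s_*+\tilde O_\mu\big((\lambda^{-1}+\lambda\ell^{-1/2})\beta\rho\big).$$
*Moreover, for $j\le3$,*
$$|\nabla^j\psi_E|\lesssim_\mu\lambda^j\sqrt\beta,\qquad |Z_E|+|\nabla Z_E|\lesssim_\mu\sqrt\beta\,\rho,\qquad |\nabla^jPZ_E|\le R^{-10}\rho .$$

*Proof.* **Inverting $\mathcal R$ on oscillations.** Consider sums $\sum z_\zeta e_\zeta$ over a symmetric set of boundedly many frequencies with $|\zeta|\asymp\lambda$. On the coefficients, $\mathcal R$ acts as $-\zeta^2(1-\lambda^{-1}\mathcal D)$. Here $\mathcal D$ is a real-linear second-order differential operator whose coefficients are 1-tame, uniformly in $\lambda$.

Truncate the Neumann series after $L$ terms. For tame data, the Gevrey bounds give a relative remainder at most $(L^C/\lambda)^L\le R^{-20}$. So any such sum with $\varpi$-tame coefficients is, up to this remainder, the image under $\mathcal R$ of a sum with $\lambda^{-2}\varpi$-tame coefficients.

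**The eddies.** For $j=0,1,2,3$, put
$$\zeta_j=\lambda(1+i)^j,\qquad m_j=\zeta_j/\bar\zeta_j=i^j,\qquad a_j=\tfrac12(1-\chi_1)\sqrt{\beta+2\operatorname{Re}(b_1\bar m_j)} .$$
The $a_j$ are $\sqrt\beta$-tame and satisfy
$$\sum a_j^2=b_0,\qquad \sum m_ja_j^2=b_1,\qquad \sum m_j^2a_j^2=0. \tag{10}$$

Let $\psi_E=\sum_ja_j(e_{\zeta_j}+e_{-\zeta_j})$ and $U=D\psi_E$. Write $\langle\cdot\rangle$ for the coefficient of $e_0$. Using the approximate inverse, solve
$$\mathcal R(Z^{1})=Uv_*,\qquad \mathcal R(Z^{2})=Uv^{1}-\langle Uv^{1}\rangle,\qquad\text{where } v^j=D\operatorname{Im}Z^j .$$
Put $Z_E=Z^1+Z^2$. Then $|\nabla Z^1|\lesssim_\mu\sqrt\beta\rho$ and $|\nabla Z^2|\lesssim_\mu\beta\rho$. Therefore
$$\mathcal E(\psi_0+\psi_E,Z_*+Z_E)=\mathcal R(Z_*)-\langle Uv^1\rangle+\tilde O_\mu(\lambda\beta^{3/2}\rho). \tag{11}$$
The bound on $PZ_E$ follows from $L$ integrations by parts in the convolution, using the kernel bounds from Lemma 6.

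**The mean stress.** Different values of $j$ do not interact in $\langle Uv^1\rangle$. Fix one, drop the index, and write $v=v_*$. Put
$$p=\frac a{2i}(v-m\bar v),\qquad r=v\,Da+2a\,Dv-A_0p,\qquad q=Dp-\frac{r-m^2\bar r}{2i}.$$
Matching powers of $\lambda$, the coefficients of $e_{\pm\zeta}$ in $Z^1$ and in $v^1$ are respectively
$$\pm\frac{av}{i\zeta}+\frac r{\zeta^2}+\tilde O_\mu(\lambda^{-3}\sqrt\beta\rho),\qquad p\pm\frac q{i\zeta}+\tilde O_\mu(\lambda^{-2}\sqrt\beta\rho).$$
The coefficients of $U$ are $\pm i\zeta a+Da$. So the contribution to $\langle Uv^1\rangle$ is $2p\,Da-2aq+\tilde O_\mu(\beta\rho/\lambda)$.

Use $\bar p=\bar mp$, $D\bar v=\Delta\phi_*$ and $\operatorname{Re}(A_0\bar v)=\nabla\psi_0\cdot\nabla\phi_*$. This gives
$$\begin{aligned}2p\,Da-2aq={}&a^2\big(-iDv+\tfrac12A_0v\big)-\tfrac i2v\,D(a^2)+ma^2s_*\\&+m^2\Big[a^2\big(2i\bar D\bar v+\tfrac12\bar A_0\bar v\big)+\tfrac i2\bar v\,\bar D(a^2)\Big].\end{aligned}$$
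Summing over $j$ with (10) yields
$$\langle Uv^1\rangle=b_0\big(-iDv_*+\tfrac12A_0v_*\big)+b_1s_*+\tilde O_\mu(\beta\rho/\lambda).$$
Insert this and Proposition 3(d) into (11). ∎

### 4.3. A cubic Reynolds stress near the centres

**Lemma 8.** *Let $\alpha$ be supported in $\{d\le4\ell\}$ and 1-tame with constants depending on $\ell$. Let $v$ have $C^{9/10}$ norm $\lesssim_\ell\rho(z)$ on each $B(z,1/M)$. Then there are a smooth real $\psi_A$ and a smooth $Z_A$, supported in $\{d\le8\ell\}$, such that*
$$D^2Z_A-D\psi_A\,(v+D\operatorname{Im}Z_A)=-\alpha v+\tilde O_\ell(\tau^{-1/4}\rho).$$
*Moreover, for $j\le3$,*
$$|\nabla^j\psi_A|\lesssim_\ell\tau^{3j-1},\qquad |Z_A|\lesssim_\ell\tau^{-4}\rho,\qquad |\nabla Z_A|\lesssim_\ell\tau^{-1}\rho .$$

*Proof.* **The cell problem.** Let $\Theta=\sum_{\zeta\ne0}\Theta_\zeta e_\zeta(\theta)$ be a real trigonometric polynomial in a fast variable $\theta$, and put $U=D_\theta\Theta$. Given a constant $v^0$, define mean-zero $Z^j$ and $v^j$ for $j=1,2,3$ by
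$$D_\theta^2Z^j=Uv^{j-1}-\langle Uv^{j-1}\rangle,\qquad v^j=D_\theta\operatorname{Im}Z^j .$$

The coefficients of $\operatorname{Im}Z^1$ are $-i\Theta_\zeta\operatorname{Im}(v^0/\zeta)$. We have $\langle Uv^0\rangle=0$. Also $\langle Uv^1\rangle=0$, because the terms from $\pm\zeta$ cancel. One more step gives
$$\langle Uv^2\rangle=-i\sum_{\zeta_1+\zeta_2+\zeta_3=0}\Theta_{\zeta_1}\Theta_{\zeta_2}\Theta_{\zeta_3}\,\zeta_3^2\,\operatorname{Im}\frac{\zeta_1\zeta_2}{\zeta_3^2}\,\operatorname{Im}\frac{v^0}{\zeta_1}.$$

Consider the triad $\{1,2i,-1-2i\}$ and its negative. Grouping the terms by $\zeta_3$, they contribute $2\operatorname{Im}(\Theta_1\Theta_{2i}\Theta_{-1-2i})$ times
$$\Big(\frac15-\frac45\Big)\operatorname{Im}\big((2+i)v^0\big)+\frac{3(3-4i)}{25}\operatorname{Im}\big((2-i)v^0\big)=\frac{12}{25}(i-2)\,v^0 .$$
Multiplying the triad by a complex number $\nu$ multiplies this quantity by $\nu$.

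Define real functions $t_1,t_{10i}$ by $\frac{12}{25}(i-2)(t_1+10i\,t_{10i})=\alpha$, and take
$$\Theta(z,\theta)=2\operatorname{Re}\sum_{\nu\in\{1,10i\}}\Big(\chi_3e_\nu+\chi_3e_{2i\nu}+\tfrac i2t_\nu e_{-(1+2i)\nu}\Big).$$
The only zero-sum triples are the two triads and their negatives. Hence $\langle Uv^2\rangle=\alpha v^0$.

**Slow modulation.** Let $v^0(z)$ be the mollification of $v$ at scale $\tau^{-5/2}$. Then
$$|v-v^0|\lesssim_\ell\tau^{-9/4}\rho,\qquad |\nabla v^0|\lesssim_\ell\tau^{1/4}\rho,\qquad |\nabla^2v^0|\lesssim_\ell\tau^{11/4}\rho .$$
Solve the cell problem with $z$ as a parameter, and put
$$\psi_A=\tau^{-1}\Theta(z,\tau^3z),\qquad Z_A=\sum_{j=1}^3\tau^{-3-j}Z^j(z,\tau^3z).$$
The stated size bounds follow. The chain rule gives
$$D^2Z_A=\sum_{j=0}^2\tau^{2-j}\big(Uv^j-\langle Uv^j\rangle\big)+\tilde O_\ell(\tau^{-3/4}\rho),$$
$$D\psi_A\,(v+D\operatorname{Im}Z_A)=\sum_{j=0}^2\tau^{2-j}Uv^j+\tilde O_\ell(\tau^{-1/4}\rho).$$
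Subtracting proves the lemma. ∎

## 5. Proof of Proposition 2

**Step 1: generating the feedback.** For $\|\sigma\|\le\delta$, define
$$\alpha_1=-\chi_2\,\frac{\bar v_*\,P\sigma}{|v_*|^2+\mu^2\rho^2},\qquad b_1=-(1-\chi_2)\,\frac{\bar s_*\,P\sigma}{|s_*|^2+\mu^2\rho^2}.$$
By Lemma 6, both are $\beta$-tame with constants depending on $\mu$. For $\delta$ small, $|\alpha_1|+|b_1|\le\beta/4$. Moreover
$$-\alpha_1v_*-b_1s_*=(1-r_\mu)P\sigma,\qquad r_\mu=\frac{\chi_2\,\mu^2\rho^2}{|v_*|^2+\mu^2\rho^2}+\frac{(1-\chi_2)\,\mu^2\rho^2}{|s_*|^2+\mu^2\rho^2}. \tag{12}$$

To estimate $r_\mu$, let $g$ be $v_*/\rho$ or $s_*/\rho$, on the corresponding region in Proposition 3(b). By (b) and tameness, on each disc of radius $L^{-C}$, some directional derivative of $\operatorname{Re}g$ or $\operatorname{Im}g$, of order at most $m_0$, is $\gtrsim1$ in modulus.

Van der Corput's sublevel estimate says that if $j\ge1$ and a real function satisfies $|h^{(j)}|\ge1$ on an interval, then $|\{|h|\le t\}|\le C_jt^{1/j}$. By Fubini, $\{|g|\le\sqrt\mu\}$ therefore has measure $\lesssim\mu^{1/(2m_0)}$ in each unit disc. Hence
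$$\|r_\mu P\sigma\|\lesssim_M\mu^c\delta. \tag{13}$$
The same estimate shows that $|v_*|\gtrsim\rho$ at some point.

**Step 2: the residual.** Take $\psi_E,Z_E$ from Lemma 7, and put $v_\sigma=D\operatorname{Im}T\sigma$. Apply Lemma 8 with
$$\alpha=\alpha_0+\alpha_1,\qquad v=v_*+D\operatorname{Im}Z_E+v_\sigma .$$
Define
$$\psi=\psi_0+\psi_E+\psi_A,\qquad Z'=Z_*+Z_E+T\sigma+Z_A .$$

Note that $\alpha_0\,D\operatorname{Im}Z_E=0$, and that $\beta\ge c\ell^{-3/2}$ on $\{d\le8\ell\}$. The two lemmas and $D^2T=H$ give
$$\mathcal E(\psi,Z')=H\sigma-\alpha_1v_*-b_1s_*-(A_0+D\psi_E+\alpha)v_\sigma+e, \tag{14}$$
where
$$\|e\|=\tilde O_\mu(\lambda^{-1}+\lambda\ell^{-1/2})+\tilde O_\ell(\tau^{-1/4}).$$

We have $|A_0+D\psi_E+\alpha|\lesssim1$, with an exponent independent of $M$ and of all later parameters. Viscosity therefore controls the fine scales: by Lemma 6 and the choice of $M$,
$$\|(A_0+D\psi_E+\alpha)v_\sigma\|\le\delta/4 .$$
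By (13) and the choice of $\mu$, we have $\|r_\mu P\sigma\|\le\delta/4$. By the choices of $\lambda,\ell,\tau$, we have $\|e\|\le\delta/4$. Since $H+P=1$, equations (12) and (14) yield
$$\|\mathcal E(\psi,Z')-\sigma\|\le3\delta/4. \tag{15}$$

**Step 3: removing the low modes exactly.** Put
$$Z''=Z'-P(Z_E+Z_A)=Z_*+H(Z_E+Z_A)+T\sigma,\qquad Z=Z''-i\,\Pi_\kappa\operatorname{Im}Z'' .$$
Then $\Pi_\kappa\operatorname{Im}Z=0$. The removed terms, together with their first two derivatives, satisfy these bounds:

- $PZ_E$ is $O(R^{-10}\rho)$, by Lemma 7;
- $PZ_A$ is $\tilde O_\ell(\tau^{-4}\beta\rho)$, by Lemmas 6 and 8;
- $\Pi_\kappa\operatorname{Im}Z''$ is $O(R^{-10}\rho)$, by Proposition 3(a) and the symbol bounds for $H$ and $T$.

Since $|D\psi|\lesssim_\ell\tau^2$, removing them changes $\mathcal E$ by at most $\delta/4$ in norm.

**Step 4: the fixed point.** By (15) and Step 3, the map
$$\sigma\longmapsto\sigma-\mathcal E(\psi,Z)$$
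sends the ball $\{\|\sigma\|\le\delta\}$ into itself.

Because $\sigma-D^2T\sigma=P\sigma$, this map is a continuous function of $P\sigma\in C^k$ and $T\sigma\in C^1$, for some finite $k$. Both are compact linear images of $\sigma$. Schauder's theorem therefore gives a fixed point. At this fixed point,
$$\mathcal E(\psi,Z)=0,\qquad \Pi_\kappa\operatorname{Im}Z=0 .$$

The function $\psi$ is smooth, so $Z$ is smooth by elliptic regularity. Furthermore,
$$D\operatorname{Im}Z=v_*+\tilde O_\mu(\ell^{-3/4}\rho).$$
Since $|v_*|\gtrsim\rho$ somewhere, $\operatorname{Im}Z\not\equiv0$.

Finally, (1) and Lemmas 7 and 8 give
$$|\nabla\psi|\le L^C,\qquad |\nabla^2\psi|+|\nabla^3\psi|\le L^C/d ,$$
where $C$ is now an absolute constant. Since $\int_{\mathbb T_R}d^{-2}\le CL$, the required norm bounds follow. This proves Proposition 2, and hence Theorem 1. ∎

## References

1. A. Azouani, E. Olson, E. S. Titi, *Continuous data assimilation using general interpolant observables*, J. Nonlinear Sci. 24 (2014).
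2. A. Cheskidov, M. Dai, *The number of degrees of freedom for the 2D Navier–Stokes equation: a connection with Kraichnan's theory of turbulence*, arXiv:2112.11606.
3. P. Constantin, C. Foias, R. Temam, *On the dimension of the attractors in two-dimensional turbulence*, Physica D 30 (1988).
4. C. De Lellis, L. Székelyhidi Jr., *Dissipative continuous Euler flows*, Invent. Math. 193 (2013).
5. B. Dubrulle, U. Frisch, *Eddy viscosity of parity-invariant flow*, Phys. Rev. A 43 (1991).
6. C. Foias, O. Manley, R. Temam, Y. Treve, *Asymptotic analysis of the Navier–Stokes equations*, Physica D 9 (1983).
7. C. Foias, G. Prodi, *Sur le comportement global des solutions non-stationnaires des équations de Navier–Stokes en dimension 2*, Rend. Sem. Mat. Univ. Padova 39 (1967).
8. U. Frisch, Z. S. She, P. L. Sulem, *Large-scale flow driven by the anisotropic kinetic alpha effect*, Physica D 28 (1987).
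9. B. García-Archilla, J. Novo, E. S. Titi, *Uniform in time error estimates for a finite element method applied to a downscaling data assimilation algorithm for the Navier–Stokes equations*, arXiv:1807.08735.
10. A. A. Ilyin, E. S. Titi, *Sharp estimates for the number of degrees of freedom for the damped-driven 2D Navier–Stokes equations*, arXiv:math/0507327.
11. D. A. Jones, E. S. Titi, *Upper bounds on the number of determining modes, nodes, and volume elements for the Navier–Stokes equations*, Indiana Univ. Math. J. 42 (1993).
12. V. Kalantarov, A. Kostianko, S. Zelik, *Determining functionals and finite-dimensional reduction for dissipative PDEs revisited*, arXiv:2111.04125.
13. A. Kostianko, A. Ilyin, D. Stone, S. Zelik, *Multi-vortices and lower bounds on the attractor dimensions for 2D Navier–Stokes equations*, arXiv:2507.04645.
14. V. X. Liu, *A sharp lower bound for the Hausdorff dimension of the global attractors of the 2D Navier–Stokes equations*, Comm. Math. Phys. 158 (1993).
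15. V. Z. Meshkov, *On the possible rate of decay at infinity of solutions of second order partial differential equations*, Math. USSR-Sb. 72 (1992).
16. M. Scholle, A. Haas, P. H. Gaskell, *A first integral of Navier–Stokes equations and its applications*, Proc. R. Soc. A 467 (2011).
17. V. I. Yudovich, *Example of the generation of a secondary stationary or periodic flow when there is loss of stability of the laminar flow of a viscous incompressible fluid*, J. Appl. Math. Mech. 29 (1965).
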